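\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\C{{\mathbf C}}
\def\B{{\mathbf B}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\dbar{\overline{\partial}}
\def\alt{\widetilde{\alpha}}
\def\eps{\varepsilon}
\def\sfp{\mathsf{p}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Bergman kernel for the minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a holomorphic function $f$ with a critical point we attach a Bergman kernel $K(f)$, defined by an $L^2$ extremal problem for the operator $\dbar+df\wedge$. We show that for an arbitrary hypersurface singularity, $K(\lambda f)$ grows like $|\lambda|^{2\alt+o(1)}$, where $\alt$ is the minimal exponent. This gives an $L^2$ criterion for higher Du Bois and higher rational singularities. We also show that $\log K$ is a plurisubharmonic function of $f$, and deduce a maximum principle for minimal exponents.
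\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex algebraic variety of dimension $n$, and let $P$ be a singular point of the hypersurface $Z$ defined by a nonzero $f\in\cO_X(X)$. The \emph{minimal exponent} $\alt_P(f)$, introduced by Saito \cite{Saito}, is the smallest root of $b(-s)/(1-s)$, where $b$ is the Bernstein--Sato polynomial of $f$ at $P$. It controls the Du Bois complex of a reduced hypersurface. Musta\c{t}\u{a}, Olano, Popa and Witaszek \cite{MOPW} proved that if $\alt_P(f)\geq p+1$, then $Z$ is \emph{$p$-Du Bois} near $P$, meaning that $\Omega_Z^q\to\underline{\Omega}_Z^q$ is a quasi-isomorphism for $q\leq p$. The converse is due to Jung, Kim, Saito and Yoon \cite{JKSY1}. Likewise, $Z$ is $p$-rational near $P$ exactly when $\alt_P(f)>p+1$; see \cite{FL}, \cite{MP2}.

The log canonical threshold $\min\{\alt_P(f),1\}$ has an analytic theory alongside the algebraic one. It is defined by an $L^2$ condition, and one studies it using $\dbar$-estimates and the plurisubharmonic variation of Bergman kernels; see \cite{DK}, \cite{Berndtsson}. This theory does not see the range $\alt_P(f)>1$, where higher Du Bois singularities occur, because $|f|^{-2}$ is never integrable. Our purpose is to construct an $L^2$ theory that sees the whole minimal exponent.

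\smallskip

\noindent
{\bf The Bergman kernel of a function.}
Let $\B\subset\C^n$ be the unit ball, with the complete K\"ahler form $-i\partial\dbar\log(1-|x|^2)$. Let $\cA$ be the Banach space of holomorphic functions $f$ on $\B$ with bounded first derivatives and with $f(0)=0$, $df(0)=0$. An \emph{$f$-cocycle} is a smooth $n$-form $u$ such that $(\dbar+df\wedge)u=0$. If $u_q$ denotes the component of $u$ of type $(n-q,q)$, this means that
$$\dbar u_q+df\wedge u_{q+1}=0\quad\text{for all}\quad q.$$
We write $u_0(0)=\ev(u)\,dx_1\wedge\cdots\wedge dx_n$, and we put
$$K(f)=\sup\big\{|\ev(u)|^2 \;\big|\; u\text{ is an $f$-cocycle on $\B$ with }\|u\|_{L^2}\leq 1\big\},\qquad \Phi(f)=\tfrac12\log K(f).$$
Thus $K(0)$ is the classical Bergman kernel at the origin.

Given $X$, $P$ and $f$ as above, we choose algebraic coordinates centered at $P$, scaled so that they identify a neighborhood of $P$ with a neighborhood of $\overline{\B}$. Then $f\in\cA$. Our main result needs no assumption on the singular locus of $Z$.

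\begin{thm}\label{thm_growth}
We have
$$\alt_P(f)=\lim_{|\lambda|\to\infty}\frac{\Phi(\lambda f)}{\log|\lambda|}.$$
\end{thm}

The limit is unchanged if we replace $\B$ by any relatively compact open neighborhood of $0$ in $\B$ with the Euclidean metric; see Lemma~\ref{lem_compare}. The reason for preferring the complete metric is the following analogue of Berndtsson's theorem \cite{Berndtsson}, in which the function $f$ takes the place of a plurisubharmonic weight.

\begin{thm}\label{thm_psh}
The function $\Phi\colon\cA\to{\mathbf R}$ is plurisubharmonic. Moreover, $\Phi(\lambda f)$ is a convex function of $\log|\lambda|$.
\end{thm}

The slopes of this convex function therefore increase to the minimal exponent. In view of the results recalled above, we obtain:

\begin{cor}\label{cor_DB}
Suppose that $Z$ is reduced, and let $p\geq 0$ be an integer.
\begin{enumerate}
\item[i)] $Z$ is $p$-Du Bois near $P$ if and only if, for every $\eps>0$ and all sufficiently large $\lambda>0$, there is a smooth $n$-form $u$ on $\B$ such that
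$$\dbar u+\lambda\, df\wedge u=0,\qquad \ev(u)=1,\qquad \|u\|_{L^2}\leq\lambda^{-(p+1)+\eps}.$$
\item[ii)] $Z$ is $p$-rational near $P$ if and only if $K(2\lambda f)>4^{p+1}K(\lambda f)$ for some $\lambda>0$.
\end{enumerate}
\end{cor}

\smallskip

\noindent
{\bf A maximum principle.}
A classical Bergman kernel is bounded in terms of any ball embedded in the domain. Here the same role is played by balls on which $f$ is bounded. A \emph{cell} for $f\in\cA$ is a holomorphic map $\psi$ from a neighborhood of $\overline{\B}$ to $\C^n$, with $\psi(0)=0$, which maps some open neighborhood $W\Subset\B$ of $0$ biholomorphically onto $\B$, where $|f|\leq 1$ on $W$.

\begin{thm}\label{thm_cell}
There is a constant $C$, depending only on $n$, such that every cell $\psi$ for a function $f\in\cA$ satisfies
$$\Phi(f)\leq\log|\det\psi'(0)|+C.$$
\end{thm}

\begin{cor}\label{cor_max}
Let $f$ be as in Theorem~\ref{thm_growth}, and let $a\in{\mathbf R}$. Suppose that for arbitrarily large $\lambda>0$ there is a holomorphic map $s\mapsto f_{\lambda,s}$ from a neighborhood of the closed unit disc to $\cA$, such that $f_{\lambda,0}=\lambda f$ and every $f_{\lambda,s}$ with $|s|=1$ has a cell with $|\det\psi'(0)|\leq\lambda^a$. Then $\alt_P(f)\leq a$.
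\end{cor}

Constant discs and diagonal linear cells give the weighted multiplicity bound of \cite[Proposition~2.1]{CDM}. In general, and in contrast with semicontinuity theorems, the functions $f_{\lambda,s}/\lambda$ need not be close to $f$, or even bounded. We do not know whether $\alt_P(f)$ is always the infimum of the numbers $a$ obtained in this way. In particular, our description of the minimal exponent is analytic, and we do not obtain a formula for it in terms of valuations.

\smallskip

\noindent
{\bf Relation to earlier work.}
The closest earlier result is that of Davis, L\H{o}rincz and Yang \cite{DLY}, who describe the minimal exponent through the poles of the meromorphic continuation of $|f|^{2s}$. A description by means of log resolutions and sheaves of logarithmic forms is due to Chen and Musta\c{t}\u{a} \cite{CM}. Theorem~\ref{thm_growth} involves neither analytic continuation nor resolution.

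The operator $\dbar+df\wedge$ comes from Higgs bundles \cite{Simpson} and Landau--Ginzburg models \cite{CV}, \cite{KL}, \cite{Fan}, \cite{LW}. For a tame function, its harmonic forms make up a finite-dimensional space governed by the $tt^*$ equations of Cecotti and Vafa. The link between the asymptotics of these equations and the spectrum was predicted in \cite{CFIV}, and proved in the language of twistor structures by Hertling \cite{Hertling}, Sabbah \cite{Sabbah} and Mochizuki \cite{Mochizuki}. Proposition~\ref{prop_V} is a version of that link, which we prove directly for $L^2$ norms. In the same finite-dimensional setting, the analogue of Theorem~\ref{thm_psh} can be deduced from the curvature formula for a Higgs subbundle of a harmonic bundle. The new features here are the extremal problem at a point and the local theory, which requires no tameness and allows non-isolated singularities.

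\smallskip

\noindent
{\bf Outline.}
Section~\ref{sec_review} collects the Hodge theory we need, and proves an extension lemma whose constants do not depend on $f$. Theorems~\ref{thm_psh} and \ref{thm_cell} are proved in Section~\ref{sec_psh}. Theorem~\ref{thm_growth} and the two corollaries are proved in Section~\ref{sec_growth}.

\section{Review of twisted Hodge theory and the Brieskorn lattice}\label{sec_review}

\subsection{K\"ahler identities}
For a holomorphic function $f$ on a K\"ahler manifold, put
$$D''=\dbar+df\wedge,\qquad D'=\partial+d\overline f\wedge,\qquad D=D'+D''.$$
These operators satisfy the usual K\"ahler identities with the Lefschetz operators $L$ and $\Lambda$; see \cite[Section~1]{Simpson} or \cite[Proposition~2.9]{LW}. Hence $D'$ anticommutes with $D''$ and with $D''^*$, and the operators $D'$ and $D''$ have the same Laplacian $\Delta$. It is half the Laplacian of $D$, and it commutes with $L$ and $\Lambda$.

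All our metrics are complete. It follows that $\Delta$ is essentially self-adjoint, and that compactly supported forms are dense for the graph norms of the operators above \cite{Chernoff}. We write $\cH$ for the space of $L^2$ harmonic $n$-forms, and $\pr$ for the orthogonal projection onto $\cH$. Harmonic forms are killed by $D'$, $D''$ and their adjoints.

Note that if $u$ is a $\lambda f$-cocycle, with $\lambda\neq0$, then
\begin{equation}\label{eq_rescale}
\textstyle\sum_q\lambda^qu_q\quad\text{is an $f$-cocycle.}
\end{equation}
Taking $|\lambda|=1$ shows that $\Phi(\lambda f)$ depends only on $|\lambda|$. Note also that when $df(0)=0$, we have $\ev(D''v)=0$ for every smooth $(n-1)$-form $v$.

\subsection{Uniform estimates on the ball}\label{sec_ball}
The K\"ahler form of $\B$ is $d\eta$, with $\eta$ bounded. Gromov's argument \cite{Gromov} then applies to the twisted Laplacian.

\begin{lem}\label{lem_gap}
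There is $c>0$, independent of $f$, such that $\Delta\geq c$ on forms of degree $k\neq n$.
\end{lem}

\begin{proof}
Since wedge products with $1$-forms anticommute, we have $Lv=D(\eta\wedge v)+\eta\wedge Dv$. If $v$ has compact support and degree $k<n$, then
$$\|v\|^2\leq\|Lv\|^2\leq C\|v\|\big(\|D^*Lv\|+\|Dv\|\big)\leq C'\|v\|\langle\Delta v,v\rangle^{1/2},$$
where the last inequality uses $[D^*,L]=i(D'-D'')$. The constants depend only on $n$ and $\sup|\eta|$. For $k>n$, use the adjoint identity for $\Lambda$.
\end{proof}

Consequently, in degrees $>n$ the operator $S=D''^*\Delta^{-1}$ has norm at most $c^{-1/2}$. It preserves smoothness, and $D''S+SD''=1$ on the domain of $D''$. In degree $n$ we have orthogonal decompositions into closed subspaces
$$L^2=\cH\oplus{\rm im}\,D''\oplus{\rm im}\,D''^*=\cH\oplus{\rm im}\,D'\oplus{\rm im}\,D'^*.$$
Moreover, every $u\in\cH$ is primitive, since $\Lambda u$ is harmonic of degree $n-2$.

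If $u$ is an $f$-cocycle in $L^2$, then $u-\pr u=D''v$ for some $v$ with $D''^*v=0$. This $v$ is smooth by ellipticity, so $\ev(u)=\ev(\pr u)$. The functional $\ev$ is bounded on $\cH$ by interior elliptic estimates, and it is nonzero because $dx_1\wedge\cdots\wedge dx_n$ is a cocycle in $L^2$. Thus $\Phi(f)$ is finite, and there is an \emph{extremal form} $u\in\cH$ with $\|u\|=1$ and
\begin{equation}\label{eq_reproducing}
\ev(v)=e^{\Phi(f)}\langle v,u\rangle\quad\text{for all $f$-cocycles $v$ in $L^2$.}
\end{equation}
All of this holds for any complete K\"ahler metric on $\B$ whose K\"ahler form has a bounded primitive.

The next lemma extends a cocycle from a small ball, and changes the function at the same time. The proof uses the Koszul complex as in \cite{Hormander}, together with a weight of the kind introduced in \cite{Andersson}.

\begin{lem}\label{lem_compare}
Let $f\in\cA$ and $0<r\leq\frac12$. Let $g$ be holomorphic on $r\B$, with $dg(0)=0$ and $|g-f|\leq A$ on $r\B$. Then every $g$-cocycle $u$ on $r\B$ satisfies
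$$|\ev(u)|\leq C(1+A)^nr^{-2n}e^{\Phi(f)}\|u\|_{L^2(r\B)},$$
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Adjoin to the algebra of forms odd generators $e_1,\ldots,e_n$, and let $\delta$ be the odd derivation that kills forms and sends $e_i$ to $x_i$. Put $\nabla=\dbar+\delta$ and $b=\sum_i\overline x_ie_i/|x|^2$. Away from $0$ we have $\nabla b=1+\dbar b$, with $\dbar b$ nilpotent, hence $\nabla\big(b(1+\dbar b)^{-1}\big)=1$. Let $\chi$ be a cutoff function equal to $1$ on $\frac r4\B$ and supported in $\frac r2\B$, with $|d\chi|\leq C/r$. Then
$$\gamma=\chi+\dbar\chi\wedge b(1+\dbar b)^{-1}$$
satisfies $\nabla\gamma=0$, and its part of degree $k$ in the $e_i$ is $O(r^{-2k})$.

Since $d(g-f)$ vanishes at $0$, we can write $d(g-f)=\sum_ix_i\theta_i$, with holomorphic $1$-forms $\theta_i$ that are $O(Ar^{-2})$ on $\frac r2\B$. The even element $\Theta=\sum_ie_i\theta_i$ satisfies $\nabla\Theta=d(g-f)$. Therefore $w=\gamma\,e^{\Theta}u$, extended by zero to $\B$, satisfies
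$$(D''+\delta)w=0\quad\text{and}\quad\|w\|\leq C(1+A)^nr^{-2n}\|u\|_{L^2(r\B)},$$
where $D''=\dbar+df\wedge$.

Write $w=\sum_kw_k$, where $w_k$ has degree $k$ in the $e_i$ and form degree $n+k$. Then $D''w_k+\delta w_{k+1}=0$. Starting from $v_{n+1}=0$, define
$$v_k=S(w_k-\delta v_{k+1})\quad\text{for}\quad k=n,\ldots,1.$$
By descending induction, $w_k-\delta v_{k+1}$ is $D''$-closed for $k\geq0$, and equals $D''v_k$ for $k\geq1$. In particular $u'=w_0-\delta v_1$ is an $f$-cocycle on $\B$, and $\|u'\|\leq C\|w\|$ by Lemma~\ref{lem_gap}. Since $w_0=\chi u$ and the smooth form $\delta v_1$ vanishes at $0$, we have $\ev(u')=\ev(u)$.
\end{proof}

\subsection{The Brieskorn lattice}\label{sec_Brieskorn}
Let $F$ be a polynomial with finitely many critical points, one of which is $0$, and with $F(0)=0$. Write $\Omega^k$ for the space of polynomial $k$-forms, and put
$$\Omega_F=\Omega^n/dF\wedge\Omega^{n-1},\qquad \cG=\Omega^n[[z]]\big/(zd-dF\wedge)\Omega^{n-1}[[z]].$$
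Then $\cG$ is a free $\C[[z]]$-module with $\cG/z\cG=\Omega_F$, and $\cG[z^{-1}]$ carries the operator
$$\vartheta(z^k\omega)=z^{k-1}F\omega+kz^k\omega.$$
Both $\Omega_F$ and $\cG$ are direct sums of their localizations at the critical points. We write $\Omega_{F,0}$ and $\cG_0$ for the summands at the origin. The module $\cG_0$ is the $z$-adic completion of the Brieskorn lattice of the germ $F$, with $z=\partial_t^{-1}$ and $\vartheta=\partial_tt$.

Let $V$ be the filtration on $\Omega_{F,0}$ induced by the $V$-filtration of the Gauss--Manin system, and put $\alpha=\alt_0(F)$. We use the following standard facts; see \cite{Malgrange}, \cite{SS} and \cite[Section~1]{JKSY2}.
\begin{itemize}
\item[(V1)] The generalized eigenspaces $C^\gamma$ of $\vartheta$ on $\cG_0[z^{-1}]$ are finite-dimensional. Every class in $V^\beta\Omega_{F,0}$ has a lift to $\cG_0$ that is a finite sum of elements of spaces $C^\gamma$, with $\gamma\geq\beta$ rational.
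\item[(V2)] The jumps of $V$ are the spectral numbers. The smallest is $\alpha$ and the largest is $n-\alpha$.
\item[(V3)] Each $V^\beta\Omega_{F,0}$ is an $\cO_{\C^n,0}$-submodule; see \cite[Proposition~1.4]{JKSY2}.
\end{itemize}
The socle of $\Omega_{F,0}$ is one-dimensional, so it lies in every nonzero submodule. By (V2) and (V3), it lies in $V^{n-\alpha}\Omega_{F,0}$.

\section{Proof of plurisubharmonicity and of the bound by cells}\label{sec_psh}

\begin{proof}[Proof of Theorem~\ref{thm_psh}]
Suppose first that $f_j\to f$ in $\cA$. By interior elliptic estimates, a subsequence of the extremal forms of the $f_j$ converges in $C^\infty_{\rm loc}$ to an $f$-cocycle of norm at most $1$. This shows that $\Phi$ is upper semicontinuous.

Now fix $f,h\in\cA$. We will show that for small $s\in\C$,
\begin{equation}\label{eq_support}
\Phi(f+sh)\geq\log|\varphi(s)|-O(|s|^3),
\end{equation}
where $\varphi$ is holomorphic and $\log|\varphi(0)|=\Phi(f)$. This suffices: applying it at each point of the line $f+\C h$, we see that $\Phi(f+sh)+\eps|s|^2$ satisfies the local sub-mean value inequality for every $\eps>0$, and we let $\eps$ go to $0$. The convexity assertion then follows, since $\Phi(\lambda f)$ depends only on $|\lambda|$.

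All operators below are those attached to $f$. Let $u$ be the extremal form of $f$, and let $T=dh\wedge$, a bounded operator. For small $s$ we put
$$u(s)=(1+sST)^{-1}u=u-sSTu(s).$$
Let $y=(D''+sT)u(s)$. From $D''S+SD''=1$, $D''T=-TD''$ and $T^2=0$, we get $y=-sSTy$, so $y=0$ for small $s$. We also have $D''^*u(s)=0$. By interior elliptic estimates, $u(s)$ is a smooth $(f+sh)$-cocycle and $\varphi(s)=\ev(u(s))$ is holomorphic, with $\varphi(0)=e^{\Phi(f)}$.

The form $Tu$ is $D''$-closed and equals $D'(hu)$. Since $D'^*\Delta^{-1}D'$ is an orthogonal projection, we obtain
\begin{equation}\label{eq_first}
\|STu\|^2=\langle Tu,\Delta^{-1}Tu\rangle=\langle hu,D'^*\Delta^{-1}D'(hu)\rangle\leq\|hu\|^2.
\end{equation}

We next use extremality to compensate for this term. For $w\in\cH$, the cocycle $hw$ has $\ev(hw)=0$, because $h(0)=0$. By (\ref{eq_reproducing}), $\overline hu$ is orthogonal to $\cH$. It is also $D'$-closed, so
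$$\overline hu=D'v$$
for some $(n-1)$-form $v\in L^2$ with $D'^*v=0$, and $v$ is smooth. The equality of the two Laplacians gives
\begin{equation}\label{eq_second}
\|D''v\|^2\leq\|D'v\|^2+\|D'^*v\|^2=\|hu\|^2.
\end{equation}
Since $u$ is harmonic, we also have
\begin{equation}\label{eq_third}
\langle Tv,u\rangle=\langle D'(hv)-hD'v,u\rangle=-\langle D'v,\overline hu\rangle=-\|hu\|^2.
\end{equation}

Consider the $(f+sh)$-cocycle $\widetilde u(s)=u(s)+\overline s(D''+sT)v$. It satisfies $\ev(\widetilde u(s))=\varphi(s)$. The form $u$, the image of $S$, and the form $D''v$ are mutually orthogonal, so
$$\|\widetilde u(s)\|^2=1+|s|^2\big(\|STu\|^2+\|D''v\|^2+2\,{\rm Re}\langle Tv,u\rangle\big)+O(|s|^3).$$
The coefficient of $|s|^2$ is nonpositive by (\ref{eq_first}), (\ref{eq_second}) and (\ref{eq_third}). This proves (\ref{eq_support}).
\end{proof}

The next proof rests on the fact that $K(f)$ does not change under certain deformations of the K\"ahler metric. For Landau--Ginzburg models, this principle goes back to \cite{CV}.

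\begin{proof}[Proof of Theorem~\ref{thm_cell}]
Let $g_0$ be our metric on $\B$, and put $g_t=g_0+t\psi^*g_{\rm Eucl}$ for $t\geq0$. Since $\psi^*g_{\rm Eucl}\leq Cg_0$, these are complete K\"ahler metrics with the same $L^2$ forms, and their K\"ahler forms have bounded primitives. Let $m(t)$ be the minimum of $\|u\|_{g_t}^2$ over $f$-cocycles with $\ev(u)=1$. By Section~\ref{sec_ball}, it is attained at a form $u^t$ that is primitive for $g_t$.

We claim that $m$ is constant. For a form $v$ of type $(n-q,q)$ and any Hermitian metric, we have $|v|^2dV\geq|v\wedge\overline v|$ pointwise, with equality if $v$ is primitive. Hence, at each point, the function $t'\mapsto|u^t|^2_{g_{t'}}dV_{g_{t'}}$ has derivative zero at $t'=t$. For $|t'-t|\leq1$ and $t'\geq 0$, its second derivative is bounded by a uniform constant times its value at $t$. Integrating over $\B$ gives
$$m(t')\leq m(t)\big(1+C|t'-t|^2\big).$$
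Exchanging $t$ and $t'$ proves the claim. Thus $m(t)=e^{-2\Phi(f)}$ for all $t$.

The $L^2$ norm of an $n$-form is unchanged when the metric is multiplied by a constant. As $t\to\infty$, the metrics $g_t/t$ converge to $\psi^*g_{\rm Eucl}$ uniformly on compact subsets of $W$. For large $t$, the form $u'=((\psi|_W)^{-1})^*u^t$ therefore has Euclidean norm at most $2e^{-\Phi(f)}$ on $\frac12\B$. It is a cocycle for a function bounded by $1$, and $\ev(u')=1/\det\psi'(0)$. Comparing this function with the zero function by Lemma~\ref{lem_compare}, we get $|\det\psi'(0)|^{-1}\leq Ce^{-\Phi(f)}$, with $C$ depending only on $n$.
\end{proof}

\begin{rmk}
Theorem~\ref{thm_psh} contains a restriction inequality with constant $1$. If $f\in\cA$ is holomorphic near $\overline\B$ and $A$ is a linear map of operator norm at most $1$, then $K(f\circ A)\leq K(f)$. Indeed, equality holds for unitary $A$. The singular value decomposition then reduces the assertion to the maximum principle on a polydisc. Taking for $A$ a projection gives an effective form of the restriction theorem for minimal exponents \cite[Theorem~E(1)]{MP1}.
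\end{rmk}

\section{Proof of the growth formula}\label{sec_growth}

We first treat a special class of polynomials. We call a polynomial $F$ of degree $d\geq2$ \emph{admissible} if its leading form has an isolated critical point, and the origin is the unique critical point of $F$ with critical value $0$. We fix such an $F$, and keep the notation of Section~\ref{sec_Brieskorn}.

\subsection{Harmonic forms on $\C^n$}
We give $\C^n$ the Euclidean metric. For real $\lambda\neq0$, let $\cH_\lambda$ be the space of harmonic $n$-forms for $\lambda F$. The Laplacian is a Schr\"odinger operator with potential $\lambda^2|dF|^2+O(1+|x|^{d-2})$, and $|dF|\geq c|x|^{d-1}$ near infinity. The standard theory of such operators applies; see \cite{KL}, \cite{Fan} and \cite[Section~2]{LW}. The spectrum is discrete, harmonic forms are Schwartz, and the Green operator preserves Schwartz forms.

We recall why the cohomology is $\Omega_F$. Away from the critical points, let $\iota$ be contraction with the vector field $\sum_i\overline{F_i}\,\partial_{x_i}/\sum_i|F_i|^2$, where $F_i=\partial F/\partial x_i$. Then $D''\iota+\iota D''=\lambda+R$, where $R$ is a nilpotent operator of order zero that is independent of $\lambda$ and commutes with $D''$. Hence
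\begin{equation}\label{eq_homotopy}
\Gamma=\iota(\lambda+R)^{-1}\quad\text{satisfies}\quad D''\Gamma+\Gamma D''=1.
\end{equation}
It follows that compactly supported, Schwartz, and smooth forms have the same $D''$-cohomology. By Dolbeault's theorem and the exactness of the Koszul complex, this cohomology is the $\C[x]$-module $\Omega_F$, placed in degree $n$. In particular the kernel of the Laplacian has constant dimension $\mu=\dim\Omega_F$, so $\cH_\lambda$ varies smoothly with $\lambda$ in the space of Schwartz forms.

By Stokes' theorem, the integral $\int u\wedge w$ pairs the cohomology for $\lambda F$ with that for $-\lambda F$. It can be computed with $u$ Schwartz and $w$ either Schwartz or polynomial, as one sees by first replacing $u$ by a compactly supported representative. Moreover, $w\mapsto *\overline w$ is an isometry from $\cH_{-\lambda}$ onto $\cH_\lambda$. Thus, if $a\in\Omega_F$ is represented by $\omega\in\Omega^n$ and by $w\in\cH_{-\lambda}$, then
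\begin{equation}\label{eq_norm}
\|a\|_\lambda:=\|w\|=\sup\Big\{\Big|\int u\wedge\omega\Big|\;\Big|\; u\in\cH_\lambda,\ \|u\|=1\Big\}.
\end{equation}
In particular, the pairing is perfect.

\begin{prop}\label{prop_V}
If $a\in V^\beta\Omega_{F,0}$ and $\eps>0$, then $\|a\|_\lambda=O(\lambda^{-\beta+\eps})$ as $\lambda\to+\infty$.
\end{prop}

\subsection{The Gauss--Manin connection in a harmonic frame}
We prepare for the proof by deriving a form of the $tt^*$ equations. Put $\lambda=e^\tau$ and $G=\lambda F$, and denote $\partial/\partial\tau$ by a dot. Let $\zeta$ be a formal variable and let $D_\zeta=D''+\zeta D'$, for the operators attached to $G$. For a Schwartz $n$-form $w$ and $\omega\in\Omega^n$, put
$$I(w,\omega)=\sum_{k\geq0}\frac{\zeta^k}{k!}\int\overline G^{\,k}w\wedge\omega\in\C[[\zeta]].$$
We have $e^{\zeta\overline G}D_\zeta=(\dbar+\zeta\partial+dG\wedge)e^{\zeta\overline G}$. Stokes' theorem then gives two identities:
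$$I(D_\zeta v,\omega)=0,\qquad\text{and}\qquad I\big(w,(\zeta d-dG\wedge)\eta\big)=0\quad\text{if}\quad D_\zeta w=0,\ \eta\in\Omega^{n-1}.$$
Since $D_\zeta D''^*+D''^*D_\zeta=\Delta$, a $D_\zeta$-closed form differs from its harmonic projection by a $D_\zeta$-exact form. Therefore, if $w$ is a Laurent polynomial in $\zeta$ with Schwartz coefficients, then
\begin{equation}\label{eq_project}
D_\zeta w=0\quad\Longrightarrow\quad I(w,\omega)=I(\pr w,\omega).
\end{equation}

Choose, by parallel transport, an orthonormal basis $u^1,\ldots,u^\mu$ of $\cH_\lambda$ that is smooth in $\tau$ and satisfies $\pr\dot u^j=0$. Substituting $z=\zeta/\lambda$, we obtain a well-defined map
$$\Psi\colon\cG\longrightarrow\C^\mu[[\zeta]],\qquad \Psi(\omega)=\big(I(u^j,\omega)\big)_j.$$
It is an isomorphism modulo $z$ by (\ref{eq_norm}), hence an isomorphism, and we extend it to $\cG[z^{-1}]$. For an element of $\cG$ lifting $a\in\Omega_F$, the constant term of its image has length $\|a\|_\lambda$.

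Let $\sfp$ be the operator that multiplies a form of type $(i,j)$ by $i$. Define matrices $U$ and $M$ by
$$\pr(Gu^j)=\sum_lU_{jl}u^l,\qquad \pr(\sfp u^j)=\sum_lM_{jl}u^l.$$
Then $M$ is Hermitian with $0\leq M\leq n$, and multiplication by $\overline G$ gives in the same way the matrix $U^*$.

\begin{lem}\label{lem_ODE}
For every fixed $a\in\cG[z^{-1}]$, we have
\begin{align}
\Psi(\vartheta a)&=\big(\zeta\partial_\zeta+M+\zeta^{-1}U-\zeta U^*\big)\Psi(a),\label{eq_theta}\\
\dot\Psi(a)&=-\big(\zeta\partial_\zeta+M-2\zeta U^*\big)\Psi(a).\label{eq_flow}
\end{align}
Moreover,
\begin{equation}\label{eq_tt}
\dot U=U+[U,M]\quad\text{and}\quad\dot M=2[U^*,U].
\end{equation}
\end{lem}

\begin{proof}
Let $u=u^j$. The equations $D'u=D''u=0$ and their derivatives in $\tau$ give
\begin{align*}
D_\zeta(Gu)&=\zeta\,dG\wedge u, & D_\zeta(\sfp u)&=(-dG+\zeta\,d\overline G)\wedge u,\\
D_\zeta(\overline Gu)&=d\overline G\wedge u, & D_\zeta\dot u&=-(dG+\zeta\,d\overline G)\wedge u.
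\end{align*}
Hence the two forms
$$(\zeta^{-1}G+\sfp-\zeta\overline G)u\qquad\text{and}\qquad\dot u-\sfp u+2\zeta\overline Gu$$
are $D_\zeta$-closed. Let $\omega\in\Omega^n$. We have $I(\sfp u,\omega)=0$, because only the $(0,n)$-component of a form contributes to $I$. We also have
$$I(\zeta^{-1}Gu,\omega)=I(u,\vartheta\omega),\qquad I(\zeta\overline Gu,\omega)=\zeta\partial_\zeta I(u,\omega),$$
$$\partial_\tau I(u,\omega)=I(\dot u,\omega)+\zeta\partial_\zeta I(u,\omega).$$
Applying (\ref{eq_project}) to the two closed forms gives (\ref{eq_theta}) and (\ref{eq_flow}) for $a=\omega$. Both identities are preserved when $a$ is multiplied by a power of $z=e^{-\tau}\zeta$, so they hold in general. Finally, differentiate (\ref{eq_theta}) in $\tau$ and apply (\ref{eq_flow}) to $a$ and to $\vartheta a$. Since $\Psi$ is surjective, we get an identity of operators, whose coefficients of $\zeta^{-1}$ and $\zeta^0$ give (\ref{eq_tt}).
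\end{proof}

By Lemma~\ref{lem_ODE}, the constant term of $\Psi$ is an isomorphism $a\mapsto a_0$ from $\Omega_F$ to $\C^\mu$ that satisfies $\dot a_0=-Ma_0$ and turns multiplication by $\lambda F$ into $U$. Fix a complete flag in $\Omega_F$ that is stable under $F$ and has $\Omega_{F,0}$ as a member. In an orthonormal basis adapted to the image of this flag, $U$ is triangular. Write
$$U=U_{\rm diag}+N,$$
with $N$ strictly triangular. The diagonal entries are $\lambda c_1,\ldots,\lambda c_\mu$, where the $c_i$ are the critical values of $F$. We use Hilbert--Schmidt norms for matrices.

\begin{lem}\label{lem_N}
The function $\nu(\tau)=\|N\|^2$ is integrable and bounded on $[0,\infty)$.
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the image of a member of the flag, and let $\Pi'=1-\Pi$. The equation $\dot a_0=-Ma_0$ gives
\begin{equation}\label{eq_Pi}
\dot\Pi=-\Pi'M\Pi-\Pi M\Pi'.
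\end{equation}
Since $\Pi'U\Pi=0$, we deduce from (\ref{eq_tt}) that
$$\partial_\tau\tr(M\Pi)=-2\|\Pi U\Pi'\|^2-2\|\Pi'M\Pi\|^2.$$
As $\tr(M\Pi)$ is bounded, $\|\Pi U\Pi'\|^2$ is integrable. Summing over the flag shows that $\nu$ is integrable. Next, $\nu=\|U\|^2-\lambda^2\sum_i|c_i|^2$, so (\ref{eq_tt}) gives
$$\dot\nu=2\nu+2\tr\big(M[U^*,U]\big)=2\nu+\tfrac12\partial_\tau\|M\|^2.$$
Integrating this identity shows that $\nu$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_V}]
By (V1), it is enough to show that for each element of $C^\gamma$, the coefficient of $\zeta^0$ in its image under $\Psi$ is $O(\lambda^{-\gamma+2\eps})$. Choose a basis of $C^\gamma$ in which the matrix $J$ of $\vartheta$ satisfies $\|J-\gamma\|\leq\eps$. Let $\sum_ka_k(\tau)\zeta^k$ be the matrix whose columns are the images of this basis. We have $a_k=0$ for all $k$ below a bound independent of $\tau$. Lemma~\ref{lem_ODE} gives
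\begin{align}
(k+M)a_k+Ua_{k+1}-U^*a_{k-1}&=a_kJ,\label{eq_A}\\
\dot a_k&=-(k+M)a_k+2U^*a_{k-1}.\label{eq_B}
\end{align}

Let $\Pi$ now be the projection corresponding to $\Omega_{F,0}$. Since $F$ is admissible, $U_{\rm diag}$ vanishes on the image of $\Pi$, and its entries on the image of $\Pi'$ are nonzero constants times $\lambda$. By Lemma~\ref{lem_N}, for large $\lambda$ the block $\Pi'U\Pi'$ is invertible with inverse $O(\lambda^{-1})$, while $\Pi'U^*\Pi$ is bounded. Fix an integer $m\geq\max\{\gamma,0\}$, and put
$$E=\sum_{k\leq m}\|\Pi a_k\|^2,\qquad\rho=\sqrt\nu+\lambda^{-1}.$$

Applying $\Pi'$ to (\ref{eq_A}) gives
$$\|\Pi'a_{k+1}\|\leq C\lambda^{-1}\big(\|a_k\|+\|\Pi a_{k-1}\|\big)+C\|\Pi'a_{k-1}\|.$$
By induction on $k$, it follows that
\begin{equation}\label{eq_far}
\|\Pi'a_k\|\leq C\lambda^{-1}\sqrt E\quad\text{for}\quad k\leq m.
\end{equation}

We have $\Pi U=\Pi N$ and $\Pi U^*=\Pi N^*$. Taking the inner product of (\ref{eq_A}) with $\Pi a_k$ and using (\ref{eq_far}), we obtain for $k<m$
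\begin{equation}\label{eq_lower}
\big\langle(k+M)\Pi a_k,\Pi a_k\big\rangle\geq(\gamma-\eps)\|\Pi a_k\|^2-C\rho E.
\end{equation}
This also holds for $k=m$, simply because $M\geq0$ and $m\geq\gamma$. On the other hand, (\ref{eq_Pi}), (\ref{eq_B}) and (\ref{eq_far}) give, for $k\leq m$,
$$\partial_\tau\|\Pi a_k\|^2=-2\big\langle(k+M)\Pi a_k,\Pi a_k\big\rangle+O(\rho E).$$
Summing over $k$ and using (\ref{eq_lower}), we conclude that
$$\dot E\leq(-2\gamma+2\eps+C\rho)E$$
for large $\tau$. By Lemma~\ref{lem_N} and the Cauchy--Schwarz inequality, $\int_0^\tau\rho=O(\sqrt\tau)$. Hence $E=O(\lambda^{-2\gamma+4\eps})$, and (\ref{eq_far}) gives $\|a_0\|=O(\lambda^{-\gamma+2\eps})$.
\end{proof}

\subsection{The growth of the Bergman kernel}

\begin{prop}\label{prop_admissible}
If $F$ is admissible, then $\Phi(\lambda F)/\log\lambda\to\alt_0(F)$ as $\lambda\to+\infty$.
\end{prop}

\begin{proof}
Put $\alpha=\alt_0(F)$. By (V2), the class of $dx_1\wedge\cdots\wedge dx_n$ in the summand $\Omega_{F,0}$ lies in $V^\alpha$. Its representative $w\in\cH_{-\lambda}$ has $\ev(w)=1$, and $\|w\|=O(\lambda^{-\alpha+\eps})$ by Proposition~\ref{prop_V}. Applying Lemma~\ref{lem_compare} to the restriction of $w$ to $\frac12\B$, we get
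$$\Phi(\lambda F)=\Phi(-\lambda F)\geq(\alpha-\eps)\log\lambda-O(1).$$

For the opposite inequality, let $\sigma\in\Omega^n$ represent a generator of the socle of $\Omega_{F,0}\subseteq\Omega_F$. On compactly supported $F$-cocycles, the map $v\mapsto\int v\wedge\sigma$ induces a nonzero functional on $\Omega_F$. It vanishes on $(x_1,\ldots,x_n)\Omega_F$, since the classes of the $x_i\sigma$ are zero. It is therefore equal to $c\cdot\ev$ for some $c\neq0$. By (\ref{eq_rescale}), every compactly supported $\lambda F$-cocycle $u'$ satisfies
$$c\cdot\ev(u')=\lambda^n\int u'\wedge\sigma=\lambda^n\int\pr(u')\wedge\sigma.$$

Now let $u$ be a $\lambda F$-cocycle on $\B$, with $\lambda\geq1$. Fix a cutoff function $\chi$, equal to $1$ near $0$ and supported in a small ball containing no other critical point of $F$. By (\ref{eq_homotopy}), the form $u'=\chi u+\dbar\chi\wedge\Gamma u$ is a compactly supported cocycle. It has $\ev(u')=\ev(u)$ and $\|u'\|\leq C\|u\|$, with $C$ independent of $\lambda$. Since the socle lies in $V^{n-\alpha}$, Proposition~\ref{prop_V} gives
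$$|\ev(u)|\leq C\lambda^n\|\sigma\|_\lambda\|u\|\leq C'\lambda^{\alpha+\eps}\|u\|.$$
Thus $\Phi(\lambda F)\leq(\alpha+\eps)\log\lambda+O(1)$.
\end{proof}

The passage to arbitrary singularities is where we need the constants in Lemma~\ref{lem_compare} to be independent of the function and polynomial in $1/r$.

\begin{proof}[Proof of Theorem~\ref{thm_growth}]
We may take $\lambda>0$. Fix $d\geq2$, and let $F$ be the sum of a general form of degree $d$ and the part of degree $<d$ of the Taylor series of $f$. By Bertini's theorem, the hypersurface $F=0$ is smooth away from the origin, so $F$ is admissible. Since $f-F$ vanishes to order at least $d$ at $P$, a theorem of Musta\c{t}\u{a} and Popa \cite[Section~6]{MP1} gives
$$|\alt_P(f)-\alt_0(F)|\leq n/d.$$

On the ball of radius $r=\lambda^{-1/d}$, the function $\lambda f-\lambda F$ is bounded independently of $\lambda$. We restrict the extremal form of each of $\lambda f$ and $\lambda F$ to this ball, and apply Lemma~\ref{lem_compare} to compare with the other function. For large $\lambda$ this yields
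$$|\Phi(\lambda f)-\Phi(\lambda F)|\leq\frac{2n}{d}\log\lambda+O(1).$$
By Proposition~\ref{prop_admissible}, the upper and lower limits of $\Phi(\lambda f)/\log\lambda$ are both within $3n/d$ of $\alt_P(f)$. Letting $d\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_DB}]
The least norm of a $\lambda f$-cocycle with $\ev(u)=1$ is $e^{-\Phi(\lambda f)}$. By Theorem~\ref{thm_growth}, the condition in i) is thus equivalent to $\alt_P(f)\geq p+1$, and we apply \cite{MOPW} and \cite{JKSY1}. By Theorems~\ref{thm_growth} and \ref{thm_psh}, the difference $\Phi(2\lambda f)-\Phi(\lambda f)$ is nondecreasing in $\lambda>0$, with limit $\alt_P(f)\log2$. The condition in ii) is thus equivalent to $\alt_P(f)>p+1$, and we apply \cite{FL}, \cite{MP2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_max}]
The function $s\mapsto\Phi(f_{\lambda,s})$ is subharmonic by Theorem~\ref{thm_psh}. On the unit circle it is at most $a\log\lambda+C$, by Theorem~\ref{thm_cell}. Hence $\Phi(\lambda f)\leq a\log\lambda+C$ for arbitrarily large $\lambda$, and Theorem~\ref{thm_growth} gives $\alt_P(f)\leq a$.
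\end{proof}

\end{document}
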